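\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\one}{\mathbf 1}
\newcommand{\Mb}{\mathbf M}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Qs}{\mathrm Q}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\BGL}{\mathrm{BGL}}
\newcommand{\et}{\text{\'et}}
\newcommand{\tp}{\mathrm{top}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator*{\colim}{colim}
\renewcommand{\setminus}{\smallsetminus}

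\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{remintro}[thmintro]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Cancellation in corank at most one over real affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Over an arbitrary real affine algebra $A$ of dimension $d$, we classify the projective modules of rank at least $d-1$ in a given stable class. They correspond to the orbits of $K_1(A)$ on a set defined by the topology of the real locus.
\end{abstract}

\section{Introduction}

Let $A$ be a commutative noetherian ring of dimension $d$. All modules below are finitely generated, and projective modules have constant rank. For a projective $A$-module $P$, let $\Sigma(P)$ be the set of isomorphism classes of modules $P'$ such that $P'\oplus A^m\simeq P\oplus A^m$ for some $m$. The module $P$ is \emph{cancellative} if $\Sigma(P)$ has a single element. By Bass's theorem this is so in rank $>d$, and the cancellation problem asks for a description of $\Sigma(P)$ in the remaining ranks.

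For affine algebras over an algebraically closed field, Suslin proved cancellation in rank $d$ \cite{Sus77}. His conjecture that it also holds in rank $d-1$ was proved by Fasel for smooth algebras in which $d!$ is invertible \cite{Fas25}, after the stably free case was treated in \cite{FRS12}. Singular surfaces and threefolds are studied in \cite{FY26}.

Over $\R$, the tangent bundle of the $2$-sphere shows that the real locus $M$ of $X=\Spec A$ must intervene. Stably free modules of rank $d$ were studied for smooth $X$ in \cite{Fas10,DTZ18}, and Banerjee proved cancellation in rank $d$ when $\dim M<d$ \cite{Ban25}. The closest earlier result is due to Banerjee, Fasel and Lerbet \cite{BFL26}. For $X$ smooth and $d\geq3$, they prove cancellation in rank $d$ if $H^d(M,\Z/2)=0$. They prove it in rank $d-1$ if moreover $H^{d-1}(M,\Z(\Lc(\R)))=0$ for every line bundle $\Lc$ on $X$. For normal $X$ (smooth if $d=3$) with $\dim M\leq d-2$, they show that stably free modules of rank $d-1$ are free.

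In this paper we determine $\Sigma(P)$ in rank $\geq d-1$, with no hypothesis on the real locus or on the singularities. The answer is simpler than the related splitting problem might suggest: there, Chern classes and topology do not suffice in corank $1$ \cite{AFL25}.

Let $P$ have rank $r$, and let $P_M$ be the associated real vector bundle on $M$. An \emph{$m$-frame} of $P_M\oplus\R^m$ is an $m$-tuple of everywhere independent sections. Appending a new basis vector turns an $m$-frame into an $(m+1)$-frame, and we put
\[
T(P)=\colim_m\ \{\text{homotopy classes of $m$-frames of }P_M\oplus\R^m\}.
\]
This is the set of homotopy classes of sections of a bundle on $M$ with fibre $O/O(r)$. The group $\colim_m\pi_0\Aut(P_M\oplus\R^m)=\KO^{-1}(M)$ acts on it. Hence so does $K_1(A)=\colim_m\Aut(P\oplus A^m)^{\mathrm{ab}}$. An isomorphism $\varphi:P'\oplus A^m\to P\oplus A^m$ carries the standard frame $(e_1,\dots,e_m)$ to a frame with class $\tau(\varphi)\in T(P)$. The $K_1(A)$-orbit of $\tau(\varphi)$ depends only on the isomorphism class of $P'$.

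\begin{thmintro}\label{thm:main}
Let $A$ be a finitely generated $\R$-algebra of dimension $d$, and let $P$ be a projective $A$-module of rank $r\geq\max(2,d-1)$. Then $\tau$ induces a bijection
\[
\Sigma(P)\xrightarrow{\ \sim\ }T(P)/K_1(A).
\]
In particular, $P$ is cancellative if, and only if, $K_1(A)$ acts transitively on $T(P)$.
\end{thmintro}

Thus two such modules are isomorphic as soon as some stable isomorphism between them can be deformed, on the real locus, to an isomorphism of the bundles themselves. Rank $1$ modules are always cancellative. Classical obstruction theory now gives explicit criteria, in which we write $L=\det P_M$.

\begin{corintro}\label{cor:suff}
In the situation of Theorem \ref{thm:main}, the module $P$ is cancellative if the following two conditions hold.
\begin{enumerate}
\item $H^r(M,\Z/2)=0$ if $r$ is odd, and $H^r(M,\Z(L))=0$ if $r$ is even.
\item $H^3(M,\Z)=0$ if $r=2$, and $H^{r+1}(M,\Z/2)=0$ if $r>2$ and $r\not\equiv3\pmod4$.
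\end{enumerate}
\end{corintro}

This contains the cancellation theorems of \cite{Ban25,BFL26} quoted above. In even dimension, rank $d-1$ now requires only mod $2$ hypotheses. If $4$ divides $d$, the single condition $H^{d-1}(M,\Z/2)=0$ suffices, so $M$ may be compact. If $\dim M\leq d-2$, then all projective modules of rank $d-1$ are cancellative, whatever the singularities. In odd dimension, on the other hand, an integral hypothesis is needed.

\begin{corintro}\label{cor:nec}
In the situation of Theorem \ref{thm:main}, suppose that $r$ is even and $P$ is cancellative. Then $2H^r(M_0,\Z(L))$ has at most two elements for every component $M_0$ of $M$.

If $A$ is smooth, $d\geq3$ and $H^{d-1}(M,\Z/2)=H^d(M,\Z/2)=0$, then a projective module $P$ of rank $d-1$ is cancellative if, and only if, $d$ is even or $H^{d-1}(M,\Z(L))=0$.
\end{corintro}

\begin{remintro}
Theorem \ref{thm:main} is optimal in two respects. It fails in rank $d-2$, because Mohan Kumar's complex algebras \cite{MK85} are real algebras with $M=\emptyset$. Also, $K_1(A)$ cannot be replaced by $\KO^{-1}(M)$: Example \ref{ex:torus} is a non-free stably free module of rank $d$ whose real bundle is trivial.
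\end{remintro}

To prove the theorem, we replace $A$ by the henselization $B$ of an affine space along $X$. This is a colimit of smooth algebras; the same device underlies the left Kan extended motivic cohomology of \cite{EM23}. A projection argument in the style of Chow's moving lemma (compare \cite{Lev06}) shows that $B$ behaves like a smooth algebra of dimension $d$. The main step is then the following computation of twisted stable cohomotopy, whose notation is explained in Section \ref{sec:prelim}.

\begin{thmintro}\label{thm:stable}
Let $d\geq\max(3,\dim A)$, and let $V$ be a vector bundle of rank $n\geq d$ on $B$. Real realization and the Hurewicz map give a homomorphism
\[
\one^{V+i}(B)\longrightarrow\pi^{V+i}(M)\oplus H^{2n+i}(B,\Q(n))
\]
which is surjective if $2n+i>d$ and bijective if $2n+i>d+1$.
\end{thmintro}

Its proof separates the $\rho$-local part from the $\rho$-torsion part and studies the latter by slices, as in \cite{BEO,ABH}. The Freudenthal theorem of \cite{ABH} turns it into a statement on unimodular elements. Finally, the rational summand is absorbed by the action of $K_1$. For this last step we follow James--Thomas \cite{JT65}, Du \cite{Du22} and Fasel \cite{Fas25}.

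\subsection*{Contents}
Section \ref{sec:prelim} introduces henselian neighbourhoods and states the results from motivic homotopy theory that we use. Section \ref{sec:vanishing} contains the vanishing statements and the proof of Theorem \ref{thm:stable}. Theorem \ref{thm:main} is proved in Section \ref{sec:cancel}. The last section contains the proofs of the corollaries and the example.

\section{Preliminaries}\label{sec:prelim}

Until the end of Section \ref{sec:cancel}, $d$ is an integer with $d\geq\max(3,\dim A)$. This is no restriction in Theorem \ref{thm:main}, since $r\geq2$. The semialgebraic set $M$ can be triangulated, and it has the homotopy type of a finite complex of dimension $\leq d$.

\subsection{Henselian neighbourhoods}
Fix a closed immersion $X\subset\A^N$. A \emph{neighbourhood} is an affine \'etale $\A^N$-scheme $Y$ together with a lift $X\to Y$, which is then a closed immersion. Neighbourhoods form a cofiltered system, and $B=\colim\Oc(Y)$ is the henselization of $\A^N$ along $X$. For a contravariant functor $F$, the notation $F(B)$ always means $\colim F(Y)$. Every vector bundle on $B$ comes from a neighbourhood.

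Projective $A$-modules, and isomorphisms between them, lift to $B$. We also use Gabber's theorem \cite{Gab94}: if $B'$ is finite over $B$, a torsion \'etale sheaf on $\Spec B'$ has the same cohomology as its restriction to $\Spec(B'\otimes_BA)$.

\begin{lem}\label{lem:real}
Let $h$ be a cohomology theory on topological spaces, possibly twisted by a vector bundle on $B$. Then $\colim_Yh(Y(\R))=h(M)$.
\end{lem}

\begin{proof}
By triangulation, $M$ is a deformation retract of an open semialgebraic subset $U\subset Y(\R)$. It suffices to find a neighbourhood $Y'\to Y$ whose real points map into $U$. Let $g$ be the sum of the squares of generators of the ideal of $X$. On the closed semialgebraic set $Y(\R)\setminus U$, the function $1/g$ is bounded above by a polynomial $f$ \cite[Proposition 2.6.2]{BCR}. Take $Y'=\{u^2=1-fg,\ u\neq0\}\subset Y\times\A^1$, with $X$ embedded by $u=1$.
\end{proof}

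\subsection{A projection lemma}

\begin{lem}\label{lem:proj}
Let $Y$ be an affine $\R$-scheme of finite type containing $X$ as a closed subscheme with ideal $I$. Let $x:Y\to\A^N$ be a morphism extending the inclusion of $X$. Let $Z\subset Y$ be closed of dimension $\leq N$, and let $R_1,\dots,R_k$ be locally closed in $(Y\setminus X)\times X$. Then there is $x':Y\to\A^N$, congruent to $x$ modulo $I^2$ and finite on $Z$, such that
\[
\dim\{(z,w)\in R_a: x'(z)=x(w)\}\leq\dim R_a-N\qquad(1\leq a\leq k).
\]
\end{lem}

\begin{proof}
Choose generators $y_1,\dots,y_m$ of $I^2$ for which $(x,y):Y\to\A^{N+m}$ is finite. This is possible: $\Oc(Y)$ is generated over $\R[x]$ by finitely many elements of $I$, and we include their squares among the $y_j$. Put $x'=x+Cy$ for a real $N\times m$ matrix $C$. For general $C$ this is a general linear projection, so it is finite on $Z$. For $(z,w)\in R_a$ we have $y(z)\neq0$, so the condition $x(z)+Cy(z)=x(w)$ has codimension $N$ in the space of matrices. The estimates for general $C$ follow.
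\end{proof}

We shall apply this when $Y$ is \'etale over $Y_0=S\times\A^N$ by a map $(\lambda,x)$, where $S$ is a point or $\Pb^d$. Put $\phi=(\lambda,x')$. Its Jacobian $J=\det(\partial x'/\partial x)$ equals $1$ on $X$, so $\phi$ is \'etale on an affine open neighbourhood $U$ of $X$. The diagonal splits off:
\begin{equation}\label{eq:split}
Y\times_{\phi,Y_0,\phi}U=U\sqcup W,\qquad p_1:W\to Y,\quad p_2:W\to U.
\end{equation}
The map $p_1$ is \'etale. The points of $p_2^{-1}(X)$ are the pairs $(z,w)\in(Y\setminus X)\times X$ with $\phi(z)=\phi(w)$.

\subsection{Motivic homotopy theory}
Let $\one$ be the motivic sphere spectrum over $\R$, and let $\rho:\one\to\Gm$ be given by $-1$. For a motivic spectrum $E$ and a vector bundle $V$ of rank $n$ on a smooth scheme $Y$, put
\[
E^{V+i}(Y)=[\one_Y,\Sigma^i\Th(V)\wedge E]_{\mathrm{SH}(Y)}.
\]
If $E$ is an $H\Z$-module, this is $E^{2n+i,n}(Y)$. The analogous twisted stable cohomotopy groups in topology are denoted by $\pi^{V+i}$. We write $\Qs=\Omega^\infty\Sigma^\infty$ for $\Pb^1$-stabilization, $S^{p,q}=S^{p-q}\wedge\Gm^{\wedge q}$, and $f_q$, $s_q$ for effective covers and slices. We use the following results.

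\begin{itemize}
\item[(M1)] Real realization identifies $\one[\rho^{-1}]^{V+i}(Y)$ with $\pi^{V+i}(Y(\R))$ \cite{Bac18}. Rationally, $\one_\Q\simeq H\Q\times\one_\Q[\rho^{-1}]$; see \cite[\S16.2]{CD19} and \cite[Lemma 39]{Bac18}.

\item[(M2)] For $q\geq0$, the slice $s_q\one$ is a finite sum of spectra $\Sigma^{a,q}H\Lambda$ with $a\geq q$ and $\Lambda$ cyclic \cite[Theorem 2.12]{RSO19}.

\item[(M3)] Let $k$ be a field of characteristic $0$ and finite virtual cohomological dimension, and let $\ell$ be a prime. If $E\in\mathrm{SH}(k)$ is bounded below and is killed by a power of $\rho$, then the slice filtration on the homotopy groups of $E/\ell$ is separated \cite[Theorem 5.3]{BEO}.

\item[(M4)] For $n\geq3$, the fibre of $S^{2n-1,n}\to\Qs S^{2n-1,n}$ is $(2n-4)$-connected. The fibre of $S^{6,3}\to\Qs S^{6,3}$ is $4$-connected. These statements follow by iterating \cite[Theorem 1]{ABH}.

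\item[(M5)] Let $Y$ be smooth and affine. Regard $V^\circ=V\setminus0$ as a motivic space over $Y$. Its space of sections $\Gamma(Y,V^\circ)$ is the simplicial set of unimodular elements of $V$ over $Y\times\Delta^\bullet$.
\end{itemize}

For (M5), note that if $\Gamma(Y,V^\circ)$ is nonempty, then $V$ has a unimodular element by affine representability \cite{AHW17}. Then $V^\circ$ is homogeneous under $\GL(V)$, and \cite[Theorem 2.4.2]{AHW18} applies. We also note that a unimodular element $s_t$ of $V[t]$ has the form $g_ts_0$ with $g_t\in\Aut(V[t])$ and $g_0=1$, since $V[t]/s_t$ is extended from $Y$ \cite{Lin81}.

\section{Vanishing statements on henselian neighbourhoods}\label{sec:vanishing}

\subsection{Cohomological dimension}

\begin{prop}\label{prop:cd}
Let $\Mb$ be a strictly $\A^1$-invariant sheaf with an additive action of $\Gm$, and let $\Lc$ be a line bundle on $B$. Then $H^i(B,\Mb(\Lc))=0$ for $i>d$.
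\end{prop}

\begin{proof}
Let $\alpha\in H^i(Y,\Mb(\Lc))$. We first arrange that the twist comes from projective space. Since $X$ is affine, $\Lc|_X$ is very ample. By general projection, $d+1$ of its sections define a quasi-finite map $X\to\Pb^d$. Lift them to sections $\lambda_j$ on $Y$. After shrinking $Y$, there are sections $\mu_j$ of $\Lc^{-1}$ with $\sum\lambda_j\mu_j=1$.

Let $Y_1\subset\Pb^d\times Y$ be the open set $\sum T_j\mu_j\neq0$. It is affine and \'etale over $Y_0=\Pb^d\times\A^N$, and the pullbacks of $\Oc(1)$ and $\Lc$ to it are isomorphic. The projection $Y_1\to Y$ has a section given by the $\lambda_j$, through which we embed $X$ in $Y_1$. It suffices to kill the pullback of $\alpha$ on an \'etale neighbourhood of $X$ in $Y_1$.

Represent this pullback by a cocycle, again called $\alpha$, in the Rost--Schmid complex \cite[Chapter 5]{Mor12}. Its support $Z$ has dimension at most $N+d-i<N$. Apply Lemma \ref{lem:proj} with $R_1=(Z\setminus X)\times_{\Pb^d}X$, which has dimension $<N$ by quasi-finiteness. We obtain a $\Pb^d$-morphism $\phi:Y_1\to Y_0$, finite on $Z$, such that $\phi(Z\setminus X)$ does not meet $\phi(X)$.

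The form $dx_1\wedge\dots\wedge dx_N$ trivializes the relative canonical bundle of $\phi$. Since $i\geq2$, the transfers on the contraction $\Mb_{-i}$ define a cochain $\phi_*\alpha$ on $Y_0$. It is a cocycle. Indeed, the differential is computed on normalizations of closures of points, and there the assertion is the compatibility of residues with finite pushforward \cite[Corollary 5.30]{Mor12}. These operations commute with the action of units on open subsets of $\Pb^d$, so they are compatible with the twist by $\Oc(1)$.

Now $H^i(Y_0,\Mb(\Oc(1)))=H^i(\Pb^d,\Mb(\Oc(1)))=0$, so $\phi_*\alpha$ is a coboundary. By \'etale base change and \eqref{eq:split},
\[
(\phi^*\phi_*\alpha)|_U=\langle J\rangle\,\alpha|_U+p_{2*}p_1^*\alpha.
\]
The last term is supported on the closed set $p_2(p_1^{-1}Z)$, which misses $X$. Remove this set, and adjoin a square root of $J$ equal to $1$ on $X$. On the resulting \'etale neighbourhood, $\alpha$ is a coboundary.
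\end{proof}

\subsection{Motivic cohomology modulo $\ell$ and $\rho$}
Fix a prime $\ell$. Let $K$ be the fibre of $\rho:\one\to\Gm$. For $q\geq0$, let $F(q)$ be the fibre of $\rho:\Z/\ell(q)\to\Z/\ell(q+1)[1]$. It is a complex of sheaves with transfers, and $(H\Z\wedge K/\ell)^{p,q}(Y)=H^p(Y,F(q))$.

\begin{lem}\label{lem:F}
Let $Y$ be smooth over $\R$.
\begin{enumerate}
\item Every class in $H^p(Y,F(q))$ is supported in codimension $\geq p-q-1$.
\item If $S\subset Y$ is closed of codimension $\geq c$ and $p\leq q+1+c$, there is a natural injection $H^p_S(Y,F(q))\to H^p_{\et,S}(Y_\C,\Z/\ell)$.
\item If $k/\R$ has transcendence degree $\leq N$, then $H^p(k,F(q))=0$ for $p>N$.
\end{enumerate}
\end{lem}

\begin{proof}
The cohomology sheaves of $F(q)$ vanish in degrees $>q+1$. Their Gersten resolutions give (1).

The \'etale sheafification of $F(q)$ is an extension of $\mu_\ell^{\otimes q}$ by $\mu_\ell^{\otimes(q+1)}$, with class $(-1)$. It is split for odd $\ell$ and non-split for $\ell=2$. In both cases it is the regular representation of $\mathrm{Gal}(\C/\R)$ over $\Z/\ell$, so its cohomology is that of $Y_\C$. By the Beilinson--Lichtenbaum theorem \cite{Voe11}, the cone of the comparison map from $F(q)$ to \'etale cohomology has cohomology sheaves only in degrees $\geq q+1$. These sheaves are strictly $\A^1$-invariant. Hence the cone has no cohomology with support in $S$ in degrees $<q+1+c$, which gives (2).

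For (3), use (1) if $p>q+1$, and (2) with $c=0$ otherwise.
\end{proof}

\begin{prop}\label{prop:LQ}
We have $H^p(B,F(q))=0$ if $q\geq d$ and $p>d$.
\end{prop}

\begin{proof}
If $p\leq q+1$, the group injects into $H^p_\et(B\otimes\C,\Z/\ell)=H^p_\et(X_\C,\Z/\ell)$. This vanishes since $X$ is affine of dimension $\leq d$.

Suppose that $c=p-q-1\geq1$, and let $\alpha\in H^p(Y,F(q))$. By Lemma \ref{lem:F}(1) and prime avoidance, $\alpha$ is supported on a closed subset $S$ of codimension $\geq c$ defined by $c$ equations. Let $\mathcal H^j$ be the $j$-th \'etale local cohomology sheaf of $\Z/\ell$ on $Y_\C$ with support in $S$. Let $T_j\subset Y$ be the closure of the image of its support.

The complement of $S$ is a union of $c$ affine open sets. For an affine open immersion $\iota$ into $Y_\C$, Artin's theorem \cite[XIV, 3.1]{SGA4} says that $R^b\iota_*\Z/\ell$ is supported in dimension $\leq N-b$. The \v Cech spectral sequence therefore gives $\dim T_j\leq N+c-j$.

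Apply Lemma \ref{lem:proj} with $Z=Y$ and $R_j=(T_j\setminus X)\times X$. We obtain a finite map $\phi:Y\to\A^N$. We have $\phi_*\alpha\in H^p(\A^N,F(q))=H^p(\R,F(q))=0$, because $p>q+1$. Base change and \eqref{eq:split} give
\[
\alpha|_U=-p_{2*}p_1^*\alpha,
\]
where now $p_2:W\to U$ is finite. It suffices to show that $p_1^*\alpha$ vanishes on $W_B=W\times_U\Spec B$. By Lemma \ref{lem:F}(2), it is enough to prove that $H^p_{\et,p_1^{-1}S}(W_B\otimes\C,\Z/\ell)=0$.

This group is computed by a spectral sequence with terms $H^a_\et(W_B\otimes\C,p_1^*\mathcal H^j)$, where $a+j=p$. By Gabber's theorem, these terms may be computed on the affine scheme $p_2^{-1}(X)_\C$. There, by the choice of $\phi$, the sheaf is supported in dimension at most $\dim T_j+d-N\leq d+c-j$. By Artin's theorem, the term vanishes if $a+j>d+c$. This inequality holds, since $p=q+1+c$ and $q\geq d$.
\end{proof}

\subsection{Stable cohomotopy}

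\begin{proof}[Proof of Theorem \ref{thm:stable}]
We first show that
\begin{equation}\label{eq:K}
(K/\ell)^{V+i}(B)=0\qquad\text{if }n\geq d\text{ and }2n+i>d.
\end{equation}
By (M2), the spectrum $K/\ell\wedge s_q\one$ is a finite extension of spectra $\Sigma^{a,q}H\Z\wedge K/\ell$ with $a\geq q$. Their groups in degree $V+i$ are $H^{2n+i+a}(B,F(n+q))$, which vanish by Proposition \ref{prop:LQ}. Hence $(K/\ell\wedge\one/f_m\one)^{V+i}(B)=0$ for every $m\geq0$.

It remains to find $m$ such that $(K/\ell\wedge f_m\one)^{V+i}(Y)=0$ for all neighbourhoods $Y$. These have dimension $N$. By the coniveau spectral sequence, it suffices to treat finitely many bidegrees $(b,w)$ over finitely generated fields $k/\R$ of transcendence degree $\leq N$. Take $m\geq0$ with $m+b>N$ and $m+w\geq0$ for all these bidegrees. Lemma \ref{lem:F}(3) gives $(K/\ell\wedge s_q\one)^{b,w}(k)=0$ for all $q\geq m$. Thus every element of $(K/\ell\wedge f_m\one)^{b,w}(k)$ lifts to $K/\ell\wedge f_q\one$ for every $q\geq m$. This last spectrum is $q$-effective, so the element lies in every step of the slice filtration. The spectrum $K\wedge f_m\one$ is bounded below and is killed by a power of $\rho$. By (M3), the element is zero. This proves \eqref{eq:K}.

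Let $C$ be the fibre of $\one\to\one[\rho^{-1}]$. It is the colimit of the fibres of the maps $\rho^j$, and each of these is a finite extension of spectra $\Gm^{\wedge a}\wedge K$ with $a\geq0$. Applying \eqref{eq:K} to $V\oplus\Oc^a$ in degree $i-a$, we get $(C/\ell)^{V+i}(B)=0$ for $2n+i>d$ and all primes $\ell$. So $C^{V+i}(B)$ is divisible for $2n+i>d$, and torsion free for $2n+i>d+1$.

By (M1), we have $C_\Q=H\Q$. The fibre $\Theta$ of $\one\to\one[\rho^{-1}]\times H\Q$ is therefore the fibre of $C\to C_\Q$. It follows that $\Theta^{V+i}(B)=0$ for $2n+i>d+1$. Finally, $\one[\rho^{-1}]^{V+i}(B)=\pi^{V+i}(M)$ by (M1) and Lemma \ref{lem:real}. The long exact sequence gives the theorem.
\end{proof}

\section{Cancellation in corank $\leq1$}\label{sec:cancel}

\subsection{Obstruction theory}
The spaces over $Y$ considered below are \emph{twisted forms}. By this we mean that they come from motivic spaces over $\R$ with an action of a general linear group, by twisting with a vector bundle.

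\begin{lem}\label{lem:obs}
Let $\Fc\to\Fc'$ be a twisted form of an equivariant map of simply connected motivic spaces with $c$-connected fibre. The map $\Gamma(B,\Fc)\to\Gamma(B,\Fc')$ is surjective on $\pi_0$ if $c\geq d-1$. It is bijective on $\pi_0$ and surjective on $\pi_1$ if $c\geq d$.

If $\Fc$ is pointed and $(d-1)$-connected, then $\pi_0\Gamma(B,\Fc)=H^d(B,\pi_d\Fc)$.
\end{lem}

\begin{proof}
The homotopy sheaves of the fibre are strictly $\A^1$-invariant \cite{Mor12}. Elementary matrices act trivially on them, so the group acts through the determinant. The coefficients in the Moore--Postnikov tower thus have the form $\Mb(\Lc)$. Only finitely many stages matter, since all neighbourhoods have dimension $N$. Now apply Proposition \ref{prop:cd}.
\end{proof}

\subsection{Unimodular elements}
Let $V$ be a bundle of rank $n\geq3$ on $B$. Let $\Pc_V$ be the space of paths in $\Qs\Th(V)$ from the zero section to the base point. The cofibre sequence defining $\Th(V)$ gives a map
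\[
u:V^\circ\longrightarrow\Pc_V.
\]
Wherever $V$ has a nowhere vanishing section, translation identifies $u$ with $V^\circ\to\Qs V^\circ$. By (M4), the fibres of $u$ are $(2n-4)$-connected.

The space $\Gamma(B,\Pc_V)$ is nonempty exactly when the class $e(V)\in\one^V(B)$ of the zero section vanishes. In that case its $\pi_0$ is a torsor under $\one^{V-1}(B)$, and its $\pi_1$ is $\one^{V-2}(B)$. For unimodular elements $s_0,s_1$, we let
\[
\delta(s_0,s_1)\in H^{2n-1}(B,\Q(n))
\]
be the Hurewicz image of $u(s_1)-u(s_0)$.

The same constructions can be made on $M$, where the fibres of $u$ are again $(2n-4)$-connected. Real realization preserves colimits and products and commutes with stabilization. It thus gives compatible maps from the section spaces over $B$ to those of the topological counterparts, and hence maps between fibres.

If $n\geq d$, then $2n-4\geq d$ unless $n=d=3$. The next lemma deals with this exception.

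\begin{lem}\label{lem:three}
Suppose that $n=d=3$, and let $s\in V$ be unimodular. Let $\Phi$ and $\Phi^\tp$ be the motivic and topological fibres of $u$ over $u(s)$. Then $\pi_0\Gamma(B,\Phi)\to\pi_0\Gamma(M,\Phi^\tp)$ is surjective. Every element with trivial image maps to the class of $s$ in $\pi_0\Gamma(B,V^\circ)$.
\end{lem}

\begin{proof}
Let $\Xc$ be $V^\circ$ pointed by $s$. It is a twisted form of $S^{5,3}$, and $\Sigma^\infty\Xc=\Sigma^{-1}\Th(V)$. Let $\Psi$ be the fibre of $\Xc\vee\Xc\to\Xc\times\Xc$. The fold map and the sum $\Xc\times\Xc\to\Qs\Xc$ induce the first of the following maps. The collapse map onto $\Xc\wedge\Xc$ induces the second:
\[
\Psi\longrightarrow\Phi,\qquad\Psi\longrightarrow\Omega\Qs(\Xc\wedge\Xc).
\]
All three spaces are $2$-connected.

We use the motivic Blakers--Massey theorem and the James model for $\Omega\Sigma\Xc$ \cite[\S\S2--3]{AWW17}. They identify both $\pi_3\Psi$ and $\pi_3$ of the fibre of $\Xc\to\Omega\Sigma\Xc$ with $\pi_4(\Xc\wedge\Xc)=\mathbf K_6^{\mathrm{MW}}$. Hence the second map is bijective on $\pi_3$. By (M4), the fibre of $\Omega\Sigma\Xc\to\Qs\Xc$ is $3$-connected, so the first map is surjective on $\pi_3$. In topology both maps are bijective on $\pi_3$: the group $\pi_3\Phi^\tp$ is the kernel of $\pi_3(S^2)\to\pi_1^s$, which is infinite cyclic and generated by the Whitehead square.

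By Proposition \ref{prop:cd} and Lemma \ref{lem:obs}, the map $\pi_0\Gamma(B,\Psi)\to\pi_0\Gamma(B,\Phi)$ is surjective. Theorem \ref{thm:stable}, applied to $V\oplus V$, gives
\[
\pi_0\Gamma(B,\Psi)=H^3(B,\pi_3\Psi)=\one^{(V\oplus V)-3}(B)=\pi_0\Gamma(M,\Phi^\tp)\oplus D,\qquad D=H^9(B,\Q(6)).
\]
This proves surjectivity. It remains to see that $D$ maps to the class of $s$.

The map $\Psi\to\Xc$ lifts to the $2$-connected cover of $\Xc$. So $\pi_0\Gamma(B,\Psi)\to\pi_0\Gamma(B,\Xc)$ factors through the homomorphism $w:H^3(B,\pi_3\Psi)\to H^3(B,\pi_3\Xc)$ induced by the fold map. Exchanging the two copies of $\Xc$ does not change $w$. This exchange acts on $D$ by $-1$, because the Thom class of $\Xc$ has odd degree $5$. Thus $w(D)=w(2D)=0$.
\end{proof}

\begin{prop}\label{prop:um}
Let $V$ be a bundle of rank $n\geq d$ on $B$.
\begin{enumerate}
\item If $c_n(V)=0$ in $H^{2n}(B,\Q(n))$, then every nowhere vanishing section of $V_M$ is homotopic to the realization of a unimodular element of $V$.
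\item Let $s_0,s_1\in V$ be unimodular, with $\delta(s_0,s_1)=0$. Let $\gamma$ be a path from $s_0$ to $s_1$ through nowhere vanishing sections of $V_M$. Then $s_0$ and $s_1$ are joined by a chain of $\A^1$-homotopies of unimodular elements.
\item If $n>d$, the chain in (2) can be chosen so that its realization is homotopic to $\gamma$ relative to the end points.
\end{enumerate}
\end{prop}

\begin{proof}
Since $n\geq d\geq3$, the map of Theorem \ref{thm:stable} is bijective for $i=0,-1$ and surjective for $i=-2$. We use (M5) to pass from motivic sections to unimodular elements.

(1) Let $t$ be the given section. Both components of $e(V)$ vanish, so $e(V)=0$. Surjectivity for $i=-1$ provides a section of $\Pc_V$ realizing the class of $u(t)$. By Lemma \ref{lem:obs}, it lifts to a unimodular element $s$. If $n\geq4$, the topological map $u$ is injective on $\pi_0$ of sections, so $s$ realizes $t$. If $n=3$, the class of $t$ comes from $\pi_0\Gamma(M,\Phi^\tp)$, and Lemma \ref{lem:three} applies.

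(2) Both components of $u(s_1)-u(s_0)$ vanish, so there is a path from $u(s_0)$ to $u(s_1)$ in $\Gamma(B,\Pc_V)$. If $n\geq4$, Lemma \ref{lem:obs} concludes the proof. If $n=3$, surjectivity for $i=-2$ lets us choose this path so that it realizes $u(\gamma)$. Together with $s_1$, it then defines a section of the fibre $\Phi$ over $u(s_0)$ whose realization is trivial. Apply Lemma \ref{lem:three}.

(3) Here $2n-4\geq d+1$. Hence the composite
\[
\pi_1\Gamma(B,V^\circ)\longrightarrow\one^{V-2}(B)\longrightarrow\pi^{V-2}(M)\cong\pi_1\Gamma(M,V_M^\circ)
\]
is surjective. We may therefore correct the chain by a loop.
\end{proof}

\subsection{Secondary Chern classes}
Let $E,E'$ be bundles of rank $r$ on a neighbourhood $Y$, and let $\varphi:E'\oplus\Oc^m\to E\oplus\Oc^m$ be an isomorphism. It is a homotopy in $\BGL_{r+m}$ between two maps to $\BGL_r$, so it defines a map
\[
\Sigma Y_+\longrightarrow\BGL_{r+m}/\BGL_r.
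\]
Restriction from $\BGL_{r+m}$ to $\BGL_r$ is surjective in motivic cohomology. For $j>r$, the Chern class $c_j$ therefore lifts uniquely to the cofibre. We denote its pullback by
\[
\delta_j(\varphi)\in H^{2j-1}(B,\Q(j)).
\]
These classes are additive under composition and invariant under $\A^1$-homotopy. By uniqueness of the lift, they do not change when $\varphi$ is replaced by $\varphi\oplus1$. The cofibre $\BGL_n/\BGL_{n-1}$ is the Thom space of the universal bundle, and the lift of $c_n$ is the Thom class. Consequently
\begin{equation}\label{eq:top}
\delta_{r+m}(\varphi)=\pm\delta(\varphi(e_m),e_m).
\end{equation}

Let $g\in\GL_m(B)$. The class $\delta_j(1_E\oplus g)$ is the component along $S^1$ of the $j$-th Chern class of the bundle on $Y\times S^1$ clutched by $1_E\oplus g$. The Whitney formula gives the following identity, due in this setting to Du \cite[Proposition 6.3]{Du22}:
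\begin{equation}\label{eq:whitney}
\delta_j(1_E\oplus g)=\sum_{a=1}^j\pm(a-1)!\,\ch_a(g)\,c_{j-a}(E).
\end{equation}
Here $\ch_a:K_1(B)\to H^{2a-1}(B,\Q(a))$ is the Chern character, and the signs depend only on $a$.

\begin{lem}\label{lem:K1}
Suppose that $r\geq d-1$. Let $x_j\in H^{2j-1}(B,\Q(j))$ be given for $j>r$. For large $m$, there is $g\in\GL_m(B)$, null-homotopic on $M$, such that $\delta_j(1_E\oplus g)=x_j$ for all $j>r$.
\end{lem}

\begin{proof}
The cohomology sheaves of $\Q(j)$ vanish in degrees $>j$. By Proposition \ref{prop:cd}, the group $H^{2j-1}(B,\Q(j))$ is thus zero for $j>d+1$.

For $a\geq d$, Theorem \ref{thm:stable} exhibits $H^{2a-1}(B,\Q(a))$ as a summand of $\one^{2a-1,a}(B)$. Let $D_a$ be its image under the unit map $\one^{2a-1,a}(B)\to\mathrm{KGL}^{2a-1,a}(B)=K_1(B)$. The Chern character preserves units. Hence $\ch_a$ maps $D_a$ isomorphically onto $H^{2a-1}(B,\Q(a))$, and $\ch_b$ vanishes on $D_a$ for $b\neq a$.

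The system \eqref{eq:whitney} is triangular with nonzero rational diagonal entries. It therefore has a solution in the sum of the groups $D_a$ with $r<a\leq d+1$. This sum is divisible and $\KO^{-1}(M)$ is finitely generated, so the solution maps to zero in $\KO^{-1}(M)$. Represent it by a matrix of large size.
\end{proof}

\subsection{Proof of the classification}

\begin{prop}\label{prop:cancel}
Let $E,E'$ be bundles of rank $r\geq d-1$ on $B$. Let $\varphi:E'\oplus\Oc^m\to E\oplus\Oc^m$ be an isomorphism such that the frame $(\varphi(e_1),\dots,\varphi(e_m))$ is homotopic on $M$ to $(e_1,\dots,e_m)$. Then $E'\simeq E$.
\end{prop}

\begin{proof}
Increase $m$ and compose $\varphi$ with an automorphism $1_E\oplus g$ given by Lemma \ref{lem:K1}. This preserves the hypothesis and lets us assume that $\delta_j(\varphi)=0$ for all $j>r$. Under this additional assumption we argue by induction on $m$, the case $m=0$ being trivial.

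Let $m\geq1$. The bundle $V=E\oplus\Oc^m$ has rank $n=r+m\geq d$. Choose a path between the two frames on $M$, and let $\gamma$ be its last component. By \eqref{eq:top} and Proposition \ref{prop:um}(2), a chain of $\A^1$-homotopies joins $\varphi(e_m)$ to $e_m$. If $m\geq2$, then $n>d$, and we choose this chain to realize $\gamma$.

By the observation following (M5), the chain lifts to a chain in $\Aut(V)$ from $1$ to an automorphism $h$ with $h\varphi(e_m)=e_m$. Replacing $\varphi$ by $h\varphi$ does not change the classes $\delta_j$. Now $\varphi$ is block triangular. It is thus $\A^1$-homotopic to $\varphi'\oplus1$, where
\[
\varphi':E'\oplus\Oc^{m-1}\longrightarrow E\oplus\Oc^{m-1}
\]
is the induced isomorphism of quotients. All the classes $\delta_j(\varphi')$ vanish.

If $m=1$, we are done. If $m\geq2$, the new frame is joined on $M$ to the standard one by a path whose last component is a null-homotopic loop. By homotopy lifting, we may take this last component to be constant. Reducing modulo $e_m$ shows that $\varphi'$ satisfies the hypothesis on frames, and induction applies.
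\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For injectivity, let $\varphi_i:P_i\oplus A^m\to P\oplus A^m$ be isomorphisms ($i=1,2$) whose classes $\tau(\varphi_i)$ lie in the same orbit. Increase $m$ and compose $\varphi_2$ with an automorphism of $P\oplus A^m$, so that the two frames become homotopic. Then $\varphi_1^{-1}\varphi_2$ carries the standard frame to a frame homotopic to the standard one. Lift $P_1$, $P_2$ and this isomorphism to $B$. By Proposition \ref{prop:cancel}, the lifted modules are isomorphic. Hence $P_1\simeq P_2$.

For surjectivity, lift $P$ to a bundle $E$ on $B$. We claim that if $V$ is a bundle of rank $r+m$ with the same Chern classes as $E$, then every $m$-frame of $V_M$ is homotopic to the realization of a split injection $\Oc^m\to V$. Let $m\geq1$. Then $r+m\geq d$ and $c_{r+m}(V)=0$. By Proposition \ref{prop:um}(1) and homotopy lifting, we may assume that the last vector of the frame is the realization of a unimodular element $s$. The other vectors give a frame of $(V/s)_M$, and the claim follows by induction on $m$.

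Apply the claim to $V=E\oplus\Oc^m$ and reduce to $A$. Every element of $T(P)$ is then represented by a split injection $A^m\to P\oplus A^m$. If $P'$ is its cokernel, this element is $\tau(\varphi)$ for an isomorphism $\varphi:P'\oplus A^m\to P\oplus A^m$.
\end{proof}

\section{Cohomological criteria and an example}

The space $O/O(r)$ is $(r-1)$-connected. Let $\Pi_j$ be the local system on $M$ given by its $j$-th homotopy group, twisted by $P_M$. Then $\Pi_r=\Z(L)$ for even $r$, and $\Pi_r=\Z/2$ for odd $r$. For $r=2$, the system $\Pi_{3}=\pi_3(O)=\Z$ is constant. For $r>2$, the group $\pi_{r+1}(O/O(r))$ is a finite $2$-group, which vanishes if $r\equiv3\pmod4$ \cite{Pae56}. Since $\dim M\leq r+1$, obstruction theory gives an exact sequence of pointed sets
\begin{equation}\label{eq:T}
H^{r+1}(M,\Pi_{r+1})\longrightarrow T(P)\longrightarrow H^r(M,\Pi_r)\longrightarrow0.
\end{equation}

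\begin{proof}[Proof of Corollary \ref{cor:suff}]
The monodromy of $\Pi_{r+1}$ factors through $\pi_0O(r)=\Z/2$. For $r>2$, this local system is therefore an iterated extension of constant systems $\Z/2$. The hypotheses make both cohomology groups in \eqref{eq:T} vanish. So $T(P)$ is a point, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nec}]
Let $r$ be even, and let $x\in H^r(M,\Z(L))$. By \eqref{eq:T} and Theorem \ref{thm:main}, there is an isomorphism $\varphi:P'\oplus A^m\to P\oplus A^m$ such that $\tau(\varphi)$ maps to $x$. Identify the orientation sheaves by $\varphi$. The generator of $\pi_r(O/O(r))$ gives the tangent bundle of $S^r$, so the Euler classes satisfy $e(P'_M)=e(P_M)\pm2x$, with a universal sign. If $P'\simeq P$, then $e(P'_M)=\pm e(P_M)$ on each component $M_0$. Thus $2x|_{M_0}$ takes at most two values.

For the second statement, $M$ has no compact component of dimension $d$, so $H^d(M,\Z)=0$. Sufficiency follows from Corollary \ref{cor:suff}. Conversely, let $d$ be odd and let $P$ be cancellative. The group $H=H^{d-1}(M_0,\Z(L))$ is finitely generated, and $H/2$ embeds in $H^{d-1}(M_0,\Z/2)=0$. So $H=2H$ is finite of odd order. By the first statement it has at most two elements, hence $H=0$.
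\end{proof}

If $K_1(A)\to\KO^{-1}(M)$ is surjective, Theorem \ref{thm:main} says that stably isomorphic modules of rank $\geq\max(2,d-1)$ are isomorphic exactly when their real bundles are. In general this fails, even for smooth $X$ with $M$ connected.

\begin{ex}\label{ex:torus}
Let $A=\R[x_i,y_i]_{1\leq i\leq3}/(x_i^2+y_i^2-1)$, so that $M=(S^1)^3$. The vector
\[
v=(y_1,\ y_2,\ y_3,\ x_1+x_2+x_3-2)
\]
is unimodular. The induced map $M\to S^3$ has degree $\pm1$, since $(0,0,0,1)$ is a regular value with one preimage. Put $P=A^4/Av$. The bundle $P_M$ is pulled back from the tangent bundle of $S^3$, so it is trivial. We claim that $P$ is not free.

Otherwise, $v$ is the first column of some $g\in\mathrm{SL}_4(A)$. Let $z$ be a generator of $H^3(\mathrm{SL}_4(\C),\Z)$. It has weight $4$. Since $X_\C\simeq\Gm^3$, the group $H^3(X(\C),\Z)=\Z$ is pure of weight $6$. Hence $g^*z=0$.

On the other hand, $\mathrm{SL}_4(\R)\simeq\mathrm{SO}(4)\cong S^3\times\mathrm{SO}(3)$, the first projection being the first column. The class $z$ restricts to twice a generator on each factor, because the corresponding representations of $\mathrm{SU}(2)$ have Dynkin indices $2$ and $4$. The first component of $g|_M$ has degree $\pm1$. The second has even degree, since the top mod $2$ class of $\mathrm{SO}(3)$ is the cube of a class of degree $1$, and such cubes vanish on a torus. So $g^*z|_M\equiv2\pmod4$, a contradiction.

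The module $P[t]$ over $A[t]$ gives the same phenomenon in corank $1$.
\end{ex}

\end{document}
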